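# Coexistence in 3-color cyclic particle systems on high-dimensional lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Color each site of $\mathbb Z^d$ with an element of $\mathbb Z_3$, and let color $i$ invade color $i-1$ across each edge at rate $\beta_i$. This is the spatial rock-paper-scissors model, the asynchronous version of the 3-color cyclic cellular automaton. Durrett asked whether its three colors coexist, for all rates or at least for some. We prove that for any positive rates that are not all equal, they coexist in every sufficiently high dimension. The proof builds a coarse-grained substitute for the tournament expansion of Gravner, Lyu and Sivakoff. Equal rates and low dimensions remain open.

## 1. Introduction

When three species prey on one another in a cycle, each advances into its prey while retreating from its predator. In space this produces waves and spirals, like those of an excitable medium. The simplest stochastic model is the 3-color *cyclic particle system* (CPS). Its state is a coloring $X_t:\mathbb Z^d\to\mathbb Z_3$, and for given $\beta_0,\beta_1,\beta_2>0$ it evolves by the rule

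$$\text{(CPS)}\qquad i-1\to i\ \text{ at rate }\ \beta_i\cdot\#\{\text{nearest neighbors of color } i\}.$$

We ask whether the waves can sustain themselves forever.

Bramson and Griffeath [2] introduced the model with equal rates. Foxall and Lyu [11] proved that it then clusters on $\mathbb Z$: any two sites agree with probability tending to one. The synchronous version, the cyclic cellular automaton (CCA), is much better understood. For $d\ge2$ it is driven by small indestructible periodic patterns [10]. Gravner, Lyu and Sivakoff [13] solved the 3-color CCA on arbitrary graphs by lifting colors to integer heights, which evolve by a monotone maximum rule. They call this the *tournament expansion*.

For the CPS in $d\ge 2$, simulations show a stationary state with all three colors [9, 16]. Problem 7 of Durrett [6], posed mainly with $d=2$ in mind, is to prove this for all rates, with partial credit for a single choice. The closest rigorous results we know concern small perturbations of the voter model in $d\ge3$ [3, 7]. They use a reaction-diffusion limit, which is not available here. To our knowledge, coexistence for the CPS was not known for any rates on any $\mathbb Z^d$.

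Neither of the deterministic tools survives asynchronous updating. Every finite pattern is eventually destroyed. One wave can also catch the wave ahead of it, and then heights cease to be well defined.

In this paper we show that the tournament expansion survives on large scales: any fixed number of successive waves spreads, at a speed that does not depend on their number. When the rates differ, a long train of waves cannot travel without collisions, and each collision has a fixed chance of starting a new train. This leads to coexistence.

## 2. Statements of results

Scale time so that $\max\beta_i=1$, and put $\beta_*=\min\beta_i$. For each ordered pair of neighbors take an independent rate 1 Poisson process of *arrows* $x\to y$, with independent marks uniform on $[0,1]$. An arrow is *$i$-open* if its mark is at most $\beta_i$, and *strong* if its mark is at most $\beta_*$. An $i$-open arrow from color $i$ to color $i-1$ changes the latter to $i$. A site is a *triple point* if it and its neighbors carry all three colors.

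**Theorem 1.** *There is an absolute constant $d_0$ such that the following hold whenever $d\ge d_0$ and $1<\max\beta_i/\min\beta_i\le d^{1/100}$.*

*(i) For every initial coloring that uses all three colors,*
$$\inf_{t\ge1}\mathbb P(0\text{ is a triple point at time }t)>0.$$

*(ii) There is a translation invariant stationary distribution under which each color occupies infinitely many sites almost surely.*

**Corollary 2.** *For any positive rates that are not all equal, the CPS coexists and does not cluster in all sufficiently high dimensions.*

We derive Theorem 1 from a criterion that is valid for all $d\ge3$. Distances are in $\ell^\infty$, and the *depth* of a site in a box is its distance from the complement. A *driven process* in a finite set $\Lambda$ starts from any coloring of $\Lambda$ and follows the CPS rule. However, the color carried by each arrow entering from outside is chosen by an arbitrary rule, which may use the past and independent randomness. The restriction of the CPS, or of a driven process, to a smaller set is a driven process.

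> **Condition (I).** There is $C_0\ge1$ such that the following holds for every $a$ and all sufficiently large $r$. Take a box with shortest side $r$ and longest side $\ell\le r^a$, and a driven process in it that starts from a single color. With probability at least $1-\exp(-r^{1/4})$, within time $C_0\ell$ of the first change at depth at least $r/10$, every site at such a depth is within $r/100$ of a site that has changed.

In words, a color that has penetrated a region of its prey cannot be stopped, however it is pursued. Related survival questions for chase-escape models are studied in [8].

**Proposition 3.** *Condition (I) holds if $d\ge d_0$ and $\beta_*\ge d^{-1/100}$.*

**Theorem 4.** *Suppose that $d\ge3$, that the rates are not all equal, and that (I) holds. Then both conclusions of Theorem 1 hold.*

Theorem 1 follows from these two statements. Section 3 collects tools, and Section 4 proves Proposition 3. Section 5 constructs the coarse tournament expansion and proves our key estimate, Lemma 5.1. Sections 6 and 7 prove Theorem 4. Constants $C,c$ depend only on $d$ and the rates unless we say otherwise, and we omit roundings.

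## 3. Driven processes

A *path* is a sequence of arrows $x_0\to x_1\to\cdots$ at increasing times. The color of a site is determined by the paths leading to it, and is inherited along one of them, its *lineage*. We use three standard estimates.

- **(P1)** The probability that some path of duration at most $t$ with at least $n$ arrows starts, or ends, at a given space-time point is at most $(2det/n)^n$.
- **(P2)** A fixed lattice path of at most $n$ edges is traversed by strong arrows within time $Cn$, except with probability $e^{-n}$.
- **(P3)** There is a norm $\mu$ with the following property [14, 15]. For $\epsilon>0$, large $r$ and $|x-y|\le r$, the least duration of an $i$-open path from $x$ to $y$, counted from a given time, is within $\epsilon r$ of $\mu(x-y)/\beta_i$, except with probability $e^{-c(\epsilon)\sqrt r}$.

To *freeze* a site for time $t$ is to require that it receive no arrow, which has probability $e^{-2dt}$.

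**Lemma 3.1.** *Let $\Lambda_1,\dots,\Lambda_m$ be disjoint. Let $Z_j\ge0$ be a bounded function of the initial state of $\Lambda_j$, the arrows into its sites, and the colors they carry. If $\mathbb EZ_j\le z_j$ for every driven process in $\Lambda_j$ with that initial state, then $\mathbb E\prod Z_j\le\prod z_j$.*

*Proof.* By approximation, assume that each $Z_j$ depends on finitely many arrows. Let $V_j$ be the largest conditional expectation of $Z_j$ that a rule can attain, given the history in $\Lambda_j$ and its next arrow. Process all arrows in chronological order. Each step makes at most one choice in one set and then reveals the next arrow of that set, using fresh randomness. This changes only one $V_j$ and does not increase its mean. Hence $\prod V_j$ is a supermartingale. ∎

The next lemma lets us *paint* a finite pattern wherever all three colors are available.

**Lemma 3.2.** *Let $V\subset G$ be boxes in the domain of a driven process $X$, with $d\ge3$. Suppose that all three colors occur in the interior of $G$ at time 0, and that $G\setminus V$ is connected and contains a cube of side 20. Prescribe a coloring of $V$. There is an event $E$, with probability bounded below in terms of $|G|$, on which this coloring appears before time 1.*

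*Moreover, there is a driven process $X'$, started from the prescribed colors on $V$ and from $X_0$ off $G$, with the following property. Given $E$, the process $X$ has the law of $X'$ conditioned on an event of probability at least $0.99$, apart from what happens in $G$ before time 1.*

*Proof.* Keep one site of each color as a source. Any connected set can be made monochromatic, since of two adjacent monochromatic components one can absorb the other. If the set touches all three sources, it can then be given any color. Removing its sites one at a time, we can leave behind any colors we like, as long as the remainder stays connected and touches the sources.

In this way, first create three new sources inside the cube. Then color $V$ in order of decreasing distance from $G\setminus V$. Let $E$ be the event that the arrows touching $G$ before time $\theta$ are exactly this sequence. Choose $\theta<1$ so small that with probability $0.99$ no arrow touches $G$ before $\theta$. Conditioning $X'$ on this last event gives the claim. ∎

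From now on, sites or cubes of a tiling are *adjacent* if they touch, even at a corner, and *connected* refers to this adjacency. We use Timár's lemma [17]: if $\mathcal C$ is a finite connected subset of a box or of $\mathbb Z^d$, and $\mathcal D$ is a component of its complement, then the elements of $\mathcal D$ adjacent to $\mathcal C$ form a connected set.

**Lemma 3.3.** *Let $\Lambda$ have shortest side $r$ and longest side $\ell\le r^a$, and let $t:\Lambda\to[0,\infty]$ be random. Call $x$ bad if $t(y)>t(x)+1$ for some adjacent $y$. Suppose that every 10-separated set $S$ is entirely bad with probability at most $100^{-2d|S|}$.*

*Let $x$ have depth at least $D$, where $D$ is large. With probability at least $1-\exp(-D^{1/3})$ the following holds for all $s$. If $t\le s$ on a connected subset of $B(x,D/2)$ of diameter at least $D/100$, then $t\le s+C\ell$ on a connected set that comes within $r/200$ of every site of depth at least $r/20$.*

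*Proof.* Consider a ball $B(x,R)\subset\Lambda$. A maximal 10-separated subset of a connected set is linked by steps of length at most 21. At most $(e\,43^d)^n$ such linked sets of size $n$ contain a given site. So, except with probability $e^{-\sqrt R}$, all bad clusters in the ball have diameter at most $R^{0.6}$, and those meeting any one axis-parallel segment have total size at most $CR$.

A connected set of diameter $R/100$ in $B(x,R/2)$ then has a site that is neither bad nor enclosed by a bad cluster. From there, follow $d$ segments toward any point of $B(x,R/2)$, making detours along the exterior boundaries of bad clusters. In $CR$ steps through good sites we come within $R/100$ of the point.

Now chain such balls. Move the center by at most $R/10$ at a time, and change the radius geometrically from $D$ to $r/50$, after which it stays fixed. Along each chain the radii sum to $O(\ell)$. The error probabilities sum to at most $\exp(-D^{1/3})$. ∎

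## 4. Invasion in high dimensions

**Proof of Proposition 3.** Let the initial color be $i-1$. The first change at any site is to color $i$, and only a changed site can carry color $i+1$. Put $M=d^{10}$ and $m=d^{0.9}$. Let $\tau(D,N)$ be the first time at which $N$ sites of $D$ have changed. Fix a center $o$ and put $D_r=\{x:|x-o|_2^2\le r\}$.

We first prove two inequalities, each of which fails with probability at most $\exp(-d^8)$. In both we examine the first $N/2$ sites of a given parity to change. The arrows into and out of these sites are disjoint, so the trials we make at them are conditionally independent.

**(a)** *If every site of $D$ has $g\ge1$ neighbors in $D'$, and $M\le N\le M^2$, then*
$$\tau\big(D',\beta_*gN/(100d)\big)\le\tau(D,N)+1.$$

After $x$ changes, look at the first arrow that either enters $x$ or is $i$-open from $x$ to one of its $g$ chosen neighbors. Each chosen neighbor is hit in this way within unit time with probability at least $\beta_*/(5d)$. A site that is hit has changed.

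Suppose fewer than $gN/(8d)$ sites are hit. Then at least half of the $gN/2$ pairs (site, chosen neighbor) have a neighbor not hit in earlier trials. So the conditional probabilities of new hits sum to at least $\beta_*gN/(20d)$. The martingale Chernoff bound gives (a).

**(b)** *If $M\le N\le d^{15}$, then $\tau(D_{r+2},d^{0.06}N)\le\tau(D_r,N)+2$.*

We use the edge-isoperimetric bound that $s$ sites span at most $s\log_2s$ edges. It follows by induction: cut the set by a coordinate hyperplane, and note that the number of crossing edges is at most the size of the smaller part.

Every $x\in D_r$ has $d$ neighbors in $D_{r+1}$, one for each coordinate. While $x$ has fewer than $4m$ changed neighbors, it loses color $i$ at rate at most $4m$. Meanwhile it sends $i$-open arrows to those $d$ neighbors at total rate at least $\beta_*d$. So with probability at least $0.9$, within unit time, $x$ has either $d^{0.08}$ changed neighbors in $D_{r+1}$, or $4m$ changed neighbors altogether. We may therefore assume that one of these alternatives holds for $N/6$ sites.

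In the first case the isoperimetric bound gives (b).

In the second case, let $D'$ be the set of sites with at least $m$ neighbors in $D_{r+2}$. If $y=x\pm e_j$, where $j$ is not among the $m$ largest coordinates of $x-o$ in absolute value, then $y\in D'$. Indeed, moving any of those $m$ coordinates toward $o$ compensates for the step, up to an error of 2. So each of our $N/6$ sites has $2m$ changed neighbors in $D'$. By the isoperimetric bound, $d^{0.8}N$ sites of $D'$ have changed. Now (a) with $g=m$ gives (b).

If $r\ge10^4d$, every site of $D_{r+40}$ has a neighbor in $D_{r-60}$, obtained by moving its largest coordinate. Twenty applications of (b), followed by (a) with $g=1$, therefore give
$$\tau(D_{r-60},M)\le\tau(D_r,M)+41.$$
Iterating at most $d^{22}$ times, we get $\tau(B(o,M),M)\le\tau(B(o',M),M)+C$ for adjacent $o,o'$. Only sites within $2\sqrt d\,M$ of $o$ are involved.

Tile the box by cubes of side $dM$, and let $t(Q)=\min_{o\in Q}\tau(B(o,M),M)$. By a union bound, $t(Q')\le t(Q)+C$ for all $Q'$ adjacent to $Q$, except with probability $\exp(-d^7)$. By Lemma 3.1, the hypothesis of Lemma 3.3 holds for $t/C$ away from the boundary. A changed site at depth $r/10$ is joined to the boundary by changed sites, which supply the required connected set of cubes. Lemma 3.3 and a union bound over its location give (I). ∎

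## 5. Coarse tournament expansion

In this section we assume $d\ge3$ and (I). A *height function* for a coloring $X$ is an integer function $h\equiv X\pmod 3$ whose values at nearest neighbors differ by at most 1. Suppose that the initial coloring has a height function $h\ge0$. We define an arrival time for height $k$ that makes sense even after heights have ceased to exist. Colors are read modulo 3.

Let $L_0$ be large and put $w_k=L_k^{3d+20}$. Let $L_{k+1}$ be the least multiple of $L_kw_k$ above $\exp(w_k^{4/3})$. Use nested tilings by *$k$-blocks* of side $L_k$ and *$k$-cells* of side $w_k$. We write $mQ$ for the cube concentric with $Q$ and $m$ times as wide. Put $s_0=t_0=0$, and for $k\ge1$ define the following times.

- For a $(k-1)$-cell $P$, let $a_k(P)$ be the first time $t\ge t_{k-1}(P)$ at which $7P$ contains color $k$. As an exception, put $a_k(P)=0$ if $t_{k-1}(P)=0$ and $h\ge k$ somewhere in $7P$.
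- For a $k$-block $q$, let $s_k(q)$ be the first $t$ for which the $(k-1)$-cells with $a_k\le t$ contain a connected set of diameter at least $L_k/10$ that meets $q$.
- For a $k$-cell $Q$, let $t_k(Q)$ be the first $t$ for which a quarter of its $k$-blocks have $s_k\le t$.

Four facts follow directly by induction.

- **(F1)** $t_k(Q)$ is a stopping time determined by $h$ and the process in $3Q$. It is 0 if $h\ge k$ on $3Q$.
- **(F2)** If $s_k(q)<\infty$, then either $3q$ contains color $k$ at time $s_k(q)$, or $s_k(q)=0$ and $h\ge k$ somewhere in $3q$.
- **(F3)** If $h\le H$ on $3Q$ and $t_k(Q)<\infty$, then colors $H+1,\dots,k$ occur in $3Q$ at nondecreasing times up to $t_k(Q)$.
- **(F4)** Suppose $t'_k$ is defined from a later starting time, with heights $h'$. If $h'\le H\le h$ on $3Q$, then $t_k(Q)\le t'_k(Q)$ for all $k\ge H$, on a common clock.

Put $v_0=41C_0$ and $v_k=(1+2d/L_k)v_{k-1}$, so that $v_k\le2v_0$.

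**Lemma 5.1.** *If $L_0$ is large, then for every $k$ and every $k$-cell $Q$, each of the following holds with probability at least $1-\exp(-w_k^{1.4})$.*

*(i) For a driven process in $5Q$: if $Q'$ is equal or adjacent to $Q$, then three quarters of the blocks of $Q'$ have $s_k\le t_k(Q)+6dv_0w_k$. In particular $t_k(Q')\le t_k(Q)+6dv_0w_k$.*

*(ii) For a driven process in $3L_kQ$: for every $j$, $\;t_k(Q\pm L_kw_ke_j)\le t_k(Q)+v_kL_kw_k$.*

The scales grow very fast with $k$, but the speed in (i) does not depend on $k$.

The case $k=0$ is trivial. Assume the lemma for $k-1$, and write $\lambda=L_{k-1}$, $w=w_{k-1}$ and $L=L_k$. An event is *negligible* if its probability is below any fixed negative power of $L$ once $L_0$ is large, uniformly in $k$ and in the driven process. For a $k$-block $q$, let $\sigma(q)$ be the minimum of $t_{k-1}$ over the $(k-1)$-cells in $41q$. The induction step rests on the following estimate.

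**Lemma 5.2.** *Consider a driven process in the $L^2$-neighborhood of $q$. Off a negligible event, every block $q'$ sharing a face with $q$ satisfies*
$$\sigma(q')\le\sigma(q)+v_{k-1}L,\qquad s_k(q')\le\max\{\sigma(q)+L^{2d+5},\ s_k(q)+v_0L\}.$$

We will twice use a *routing argument*. Join a block of a cell $Q$ to a block of a cell $Q'$ by correcting the coordinates in order. For a uniformly chosen pair of blocks, the $j$th leg lies on a uniformly chosen member of a family of parallel rows of blocks. Suppose that at most a fraction $1/(100d)$ of each family is faulty. Then 99% of all pairs are joined without faults. Hence any quarter of the blocks of $Q$ is joined without faults to at least 96% of the blocks of $Q'$.

**Proof of Lemma 5.1 from Lemma 5.2.** Call a row faulty if Lemma 5.2 fails at one of its blocks. Since $\sigma(q)\le s_k(q)$, moving $m$ blocks along any other row increases $s_k$ by at most $v_{k-1}Lm+L^{2d+5}$.

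Each row has at most $2w_k$ blocks, so it is faulty with probability at most $1/L$. Split each family into $(3L)^{d-1}$ classes, within each of which the $L^2$-neighborhoods of the rows are disjoint. Since $d\ge3$, each class has more than $w_k^{1.5}$ rows. By Lemma 3.1, the routing argument applies except with probability $\exp(-w_k^{1.4})$. (This is an estimate of surface order, in the spirit of [4].) So 96% of the blocks of $Q'$ have
$$s_k\le t_k(Q)+v_{k-1}\big(|Q-Q'|_1+2dw_k\big),$$
where $|Q-Q'|_1$ is the $\ell^1$ distance between the centers. Both parts follow. ∎

It remains to prove Lemma 5.2. The idea is that if the region reached by color $k$ had a long boundary, the cells just outside it would fill with prey. One site of color $k$ that survives a little longer could then invade them all. Such a survival has probability $L^{-o(1)}$, and there are polynomially many opportunities for it.

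In the rest of this section, *cells* are $(k-1)$-cells and *small blocks* are $(k-1)$-blocks. Put
$$\rho=w^{4/3}/\sqrt{\log w},\qquad \eta=L^{-1/100}.$$
Thus $w^{1.1}\ll\rho=o(\log L)$. A cell $P$ is *ripe* if $7P$ has no color $k$ and $5P$ has at most $w$ sites of color $k+1$. It is *lit since time $u$* once a quarter of its small blocks have contained color $k$ at some time after $u$. The *tube* of a row of small blocks $b$ is the union of the cubes $5b$.

**Lemma 5.3.** *Consider a driven process in the $\rho^2$-neighborhood of $P$. Suppose that initially $5P$ has no color $k$ and at most $w$ sites of color $k+1$, and that color $k$ occurs within $20\rho$ of $P$. Then $P$ is lit by time $C\rho$ with probability at least $e^{-C\rho}$.*

*Proof.* Mark a site of color $k$ nearest to $5P$ in $\ell^1$, and move the mark whenever a strictly nearer one appears. Keep the marked site frozen. For time $C\rho$ this costs a factor $e^{-C\rho}$ and leaves the other arrows Poisson.

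The set $Z$ of sites strictly nearer than the mark has never contained color $k$. Fix a site of color $k-1$ in $5P$. Join it to each site of $Z$ by a lattice path along which the distance to $5P$ is nondecreasing. By (P2), with probability at least $1/2$, all of $Z$ has color $k-1$ after time $C\rho$. From then on the mark approaches $5P$ at rate at least $\beta_*$. So with probability at least $e^{-C\rho}$ it is a nearest neighbor of $5P$ by time $C\rho$.

At that moment, prescribe all arrows into $5P$ and the mark for the next $w^{-d-1}$ time units. First, at most $w$ arrows turn all of $5P$ to color $k-1$. Then at most $Cw$ arrows draw a line of color $k$, outside $3P$, up to the center of a face of $3P$. This has probability at least $e^{-Cw\log w}\ge e^{-\rho}$.

Now $3P$ is monochromatic, and only colors $k-1$ and $k$ occur within $w/2$ of the tip of the line. By (P1) and (P2), with high probability color $k$ reaches depth $10\lambda$ in $3P$ within time $\lambda^2$. With high probability, the conclusion of (I) also holds for all tubes in $3P$. Then every small block of $P$ is reached within time $Cw$. ∎

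**Proof of Lemma 5.2.** We discard negligible events freely, and take union bounds over polynomially many sites and times. By induction, the conclusions of Lemma 5.1 hold at every cell of $43q$. This gives the first inequality. It also shows that $t_{k-1}$ changes by at most $Cw$ between adjacent cells.

We may assume $\sigma(q)<\infty$. Center the coordinates at $q$ and restart the clock at $\sigma(q)$. Extend the process to negative times as a constant coloring with no arrows.

*Step 1: typical behavior.* Up to time $L^{2d+5}$ we may assume (a)–(c) below. We also assume (P2), at all integer starting times, for a fixed shortest path between any two sites and every $n\ge L^{1/10}$.

**(a)** Paths of duration $w^{1.1}$ have fewer than $\rho$ arrows. Paths of duration $3\eta$ have fewer than $w$ arrows. No site receives more than $\log L$ arrows in unit time.

This follows from (P1) and the Poisson tail.

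**(b)** A cell $P\subset41q$ is ripe at all times in $[t_{k-1}(P)+Cw,\ a_k(P))$.

Suppose this interval is nonempty. By Lemma 5.1(i), half of the small blocks of $P$ have $s_{k-1}\in[t_{k-1}(P),t_{k-1}(P)+Cw]$. By (F2), color $k-1$ is then present next to each of them. In the second alternative of (F2) this holds because $h\le k-1$ on $7P$. These sites keep their color, so $5P$ acquires $w^{d-0.4}$ sites of color $k-1$.

Starting from an integer time, consider $d+1$ rounds of length $Cw$. Call a lattice line of $5P$ *slow* if in some round it is not traversed in both directions by strong arrows. By (P2) and independence, it is negligible that more than $\sqrt w$ lines are slow.

Call a value of a coordinate *good* if no slow line has that coordinate fixed at that value. Some site of color $k-1$ has all its coordinates good. In $d$ rounds its color reaches every site with at least one good coordinate, by correcting that coordinate first. One more round fills every line that is not slow. Each remaining site lies on two slow lines, so there are at most $w$ of them.

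**(c)** Let $u$ range over a fixed polynomial set of times, and let $P\subset B(0,200L)$ be ripe at $u$. Within time $Cw$ of $P$ being lit since $u$, so is each adjacent cell.

The sites of color $k+1$ meet at most $Cw$ tubes, out of $(w/\lambda)^{d-1}\ge w^{1.8}$ in each direction. Apply (I) to the other tubes, then Lemma 3.1 to disjoint classes of them, and then the routing argument.

*Step 2: chances.* We define two kinds of opportunity for color $k$ to reach a cell $y$.

An integer time $u$ is a *direct chance* for $y$ if some chain of adjacent cells in $B(0,200L)$, all ripe at $u$, leads from $y$ to within $10\rho$ of color $k$. By Lemma 5.3, the last cell is then lit within time $C\rho$ with conditional probability $L^{-o(1)}$.

For the second kind we tilt the time axis. Let $\phi(x)=\pm L^{-1/10}x_j$, truncated at $\pm L$, and evaluate $\phi$ on a cell at its center. Let $\mathcal G_s$ be generated by the initial data, the auxiliary randomness of the driving rule, and all arrows arriving at $(x,t)$ with $t-\phi(x)\le s$.

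On the event (a), $X_t(x)$ is determined by $\mathcal G_{t-\phi(x)+\eta}$ for $x\in B(0,201L)$. Indeed, $t-\phi(x)$ increases by less than $\eta$ along any backward path. Such a path needs time much longer than $L$ to reach the boundary, so the relevant choices of the driving rule are determined too.

For $s\in\eta\mathbb Z$, an *ember* is a site $z\in B(0,201L)$ that has color $k$ and receives no arrow during $[s+\phi(z)-\eta,\ s+\phi(z)]$. Put $u(P)=s+\phi(P)+w^{1.05}$. Call $s$ a *tilted chance* for $y$ if there is a chain of adjacent cells in $41q$, starting at $y$, such that:

- every cell $P$ of the chain is ripe at time $u(P)\ge0$;
- every cell is at distance at least $3\rho$ from all embers;
- the last cell is within $4\rho$ of an ember.

To decide whether $s$ is a chance, first reveal $\mathcal G_s$, which determines the embers. Then, for each cell $P$ at distance at least $3\rho$ from them, reveal the arrows within $2\rho$ of $P$ up to time $u(P)$.

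Suppose that $s$ is a chance, with last cell $P$ and ember $z$. No later arrow into $z$ has been revealed, so we can freeze $z$ until $u(P)+\eta$ at a cost of $L^{-o(1)}$. At that time $5P$ still has no color $k$, by (a), and no later arrow within $\rho^2$ of $P$ has been revealed. So by Lemma 5.3, $P$ is lit within time $C\rho$ with conditional probability $L^{-o(1)}$. The outcome is determined by $\mathcal G_{s+\rho^2}$. These statements hold up to the failure of (a), whose conditional probability is negligible off a negligible event.

It follows that along a progression of values of $s$, or of $u$, with step $\rho^2$, it is negligible that $L^{1/100}$ consecutive chances all fail. There are at most $\rho^2/\eta$ such progressions. After a success, (c) carries color $k$ back along the chain. Here the times $u(P)$ of adjacent cells differ by less than $\eta$, and by (a) neither cell contains color $k$ in between. So we may assume the following.

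**(d)** If $y$ has $L^{1/40}$ direct chances, or $L^{1/40}$ tilted chances for one $\phi$, then $y$ contains color $k$ at some time after the first of them and within $L^{d+1}$ of the last. A tilted chance is timed at $u(y)$.

*Step 3: color $k$ does not come near an unreached cell late.* Let $y\subset41q$, let $r\in\{L^{1/10},50L\}$, and let $T\le2L^{2d+4}$. We claim:

**(e)** If $a_k(y)>T+L^{d+2}$, then color $k$ is not within $r$ of the center of $y$ at any time in $[t_{k-1}(y)+r^3,\ T]$.

Let $f(u)$ be the distance from that center to color $k$, truncated at $2r$. Call an integer $u$ a *record* if $f(u)<2r$ and $f(u')\ge f(u)$ for all integers $u'\in[u-Cr,u]$.

Every record in $[t_{k-1}(y)+r^2,T]$ is a direct chance. Indeed, $y$ is ripe by (b), which suffices if $f(u)\le10\rho$. Otherwise the ball of radius $f(u)-\rho$ has had no color $k$ for time $Cr$, so it is monochromatic by (P2). By (d), there are thus fewer than $\sqrt r$ records.

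If (e) fails at some time, that time is preceded by a stretch of length $r^{2.4}$ with no record. In its second half $f=2r$, since otherwise we would find a record by repeatedly stepping back to a smaller value. After the stretch, $f$ descends to at most $r+\rho$ in steps of at most $\rho$, and each new minimum is a record. This gives $r/(2\rho)>\sqrt r$ records, a contradiction.

*Step 4: conclusion.* There are fewer than $L^d$ cells in $41q$. So we can choose an integer $T\in[L^4,L^{2d+4}]$ such that none of them has $a_k\in(T,T+L^{d+3}]$. Let $Y$ be the set of cells in $41q$ with $a_k\le T$.

*Case 1: $Y$ has a component $\mathcal C$ of diameter at least $L/100$.* We show that every component of $41q\setminus\mathcal C$ has diameter less than $L/100$. This gives $s_k(q')\le T$, as required.

Suppose not. By Timár's lemma, the cells of a large component that are adjacent to $\mathcal C$ form a connected set $\Gamma$, disjoint from $Y$. Since $\Gamma$ separates two large sets, it has diameter at least $L/300$. Take distant cells $y,y'\in\Gamma$ with $t_{k-1}(y)\le t_{k-1}(y')$. Choose $\phi$ so that $g=t_{k-1}-\phi$ satisfies $g(y')-g(y)\ge cL^{0.9}$. Walk in $\Gamma$ from $y$ to $y'$. For $1\le i\le L^{0.3}$, let $P_i$ be the first cell with $g\ge g(y)+i\sqrt L$.

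Let $P'\in\mathcal C$ be adjacent to $P_i$. Color $k$ is present in $7P'$ at time $a_k(P')$. Otherwise the exception in the definition would apply with $h>k$ on all of $7P'$, and (F1) would give $a_k(P_i)=0$. By (e),
$$t_{k-1}(P_i)-Cw\le a_k(P')\le t_{k-1}(P_i)+L^{0.3}.$$
Follow the lineage of this color $k$ back for unit time. By (a), it rests somewhere for time $3\eta$ without receiving an arrow. Hence there is an ember within $2\rho$ of $P_i$ for some
$$s\in[g(P_i)-Cw,\ g(P_i)+2L^{0.3}].$$

All cells of the walk up to $P_i$ have $g\le g(P_i)$, so by (b) each is ripe at its time $u(P)$. By (e), no ember is within $4\rho$ of $y$. Stopping the walk when it first comes within $4\rho$ of an ember shows that $s$ is a tilted chance for $y$.

These values of $s$ are distinct for different $i$. So (d) puts color $k$ in $y$ between times $t_{k-1}(y)$ and $T+L^{d+3}$. This contradicts $y\notin Y$ and the choice of $T$.

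*Case 2: all components of $Y$ are smaller.* Then some cell $y$ lies outside $Y$. Apply (e) with $r=50L$ and with $T+L^2$ in place of $T$. The cube $41q$ has no color $k$ during $[T,T+L^2]$, so it has the single color $k-1$ at time $T+L^2$. Also $s_k(q)>T+L^2$.

By (F2), a site of $3q$ has changed again by time $s_k(q)$. Apply (I) to $41q$, with a union bound over integer starting times. A site of $q'$ has then changed by time $s_k(q)+v_0L$. It is joined to the boundary of $41q$ by sites that took color $k$ after time $T$. Hence $s_k(q')\le s_k(q)+v_0L$. ∎

By Lemmas 5.1(i) and 3.1, Lemma 3.3 applies to $t_J/(6dv_0w_J)$ on the lattice of $J$-cells. In the original units, $t_J$ therefore spreads over distance $\ell$ in time $C\ell$, **with $C$ independent of $J$**.

## 6. On lanes without triple points

From now on we also assume that the rates are not all equal.

A box is *clean* if it has no triple point. Then no unit square carries three colors, so the box has a height function, which changes by at most 1 over any two steps. While the box stays clean, each color change raises the height by 1, and $h(y)\ge h(x)$ after a strong arrow $x\to y$. This is the asynchronous form of the tournament rule of [13].

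A *lane* is a box of length $\ell=4nW$ whose other sides are $W$. A *target* is a cube of side $W$ in it. A set is *visited* when it contains a triple point. Put $T=\ell^3$. In this section $n$ is fixed and $W\to\infty$.

**Proposition 6.1.** *There is $p_0>0$, independent of $n$, with the following property. Let $u=T$, or let $u=0$ if the lane starts with at most two colors. Uniformly over targets and driven processes in the $W/2$-neighborhood of the lane,*
$$\mathbb P(\text{target visited in }[0,u+2T])\ \ge\ p_0\,\mathbb P(\text{lane visited in }[u,u+T])-o(1).$$

Call a sub-box *calm* at time $t$ if it is clean during $[t-\ell^{3/2},t]$, or if it starts with at most two colors and is clean during $[0,t]$.

**Lemma 6.2.** *Fix $J$. With probability $1-o(1)$, the following hold for every sub-box $K$ that is calm at a time $t\le3T$, and every $r\ge W^{1/3}$.*

*(i) At time $t$, heights at depth at least $r$ exceed the minimum over $K$ by at most $C\operatorname{diam}(K)/r$.*

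*(ii) Let $s\le T$ and $J-H>C(1+s/r)$. Suppose that for more than $W^{1/10}$ $J$-cells $Q$ at depth at least $r$, the colors $H+1,\dots,J$ occur in $3Q$ at nondecreasing times in $[t,t+s]$. Then $K$ is visited by time $t+s+1$.*

*Proof.* Choose $i$ with $\beta_i>\beta_{i+1}$, and a small constant $\epsilon$. Suppose a site $x$ at depth $r$ rises to height $k+1\equiv i+1$ at time $v$, after $K$ has been clean for time $\epsilon r$. Its lineage gives an $(i+1)$-open path from a site $y$ that had height at least $k+1$ at time $v-\epsilon r$.

By (P3), an $i$-open path from the same point reaches $x$ by time $v-cr$. By (P1), both paths stay in $K$. The set $\{h\ge k\}$ spreads along $i$-open arrows. So $x$ had height $k$ by time $v-cr$, and did not change again before $v$.

Hence $x$ changes at most $C(1+s/r)$ times in a time interval of length $s$, provided that $K$ is clean during it and for time $\epsilon r$ before it. If $K$ starts with two colors, the same bound holds from time 0, since by (P1) $x$ changes at most once before time $\epsilon r$.

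By (P2), all heights in $K$ at time $t$ are at least the height of $x$ at time $t-C\operatorname{diam}(K)$. If that time is negative, they are at least the initial height of $x$ minus 1. This proves (i).

Suppose $K$ stays clean until $t+s+1$. Whenever $3Q$ holds three colors, Lemma 3.2 gives a probability $c(J)>0$ of a triple point in $5Q$ within unit time. By Lemma 3.1 and a union bound over boxes and integer times, we may assume that at most $W^{1/10}$ cells do so during $[t,t+s]$.

So for one of the cells in (ii), the heights in $3Q$ take at most two consecutive values at each time. The successive colors then occur at strictly increasing heights, and the center of $Q$ changes at least $J-H-3$ times. This contradicts the bound above. ∎

The *middle* of a cube of side $r$ is its part at depth at least $r/4$.

**Lemma 6.3.** *For each $J$ there is $p(J)>0$ with the following property. Let $z$ be a triple point at time 0. Let $K$ be a clean cube of large side $r$, with a corner at $z+(\pm3,\dots,\pm3)$ and extending away from $z$. Normalize its heights to have minimum in $\{0,1,2\}$.*

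*There is an event of probability at least $p(J)$, the same for all such cubes with this corner, given which the following has probability at least $0.9$: $\;t_J\le Cr$ on a connected set of $J$-cells of diameter at least $r/10$ in the middle of $K$.*

*Proof.* Let $z'$ be the corner, and put
$$h^*(x)=\max\{h(x),\ h(z')+J+D-|x-z'|_1\},$$
where $D$ is large in terms of $J$. This is again a height function. Since $h$ drops by at most 1 in two steps, $h^*=h$ beyond distance $2(J+D)+2$ from $z'$. Paint the corresponding coloring by Lemma 3.2.

For the process started from $h^*$, (F1) gives $t_J=0$ on a large cube of cells near the corner. Lemma 3.3 gives the conclusion for that process with probability at least $0.99$. By (F1), the times $t_J$ in the middle of $K$ are the same for the two processes. ∎

**Proof of Proposition 6.1.** Let $f(t)$ be the distance, along the lane, from the center of the target to the nearest triple point of the lane. Let $\sigma$ be the first time at which $f$ is finite and minimal over the preceding $\ell^{3/2}$ time units. When $u=T$ we require $\sigma\ge\ell^{3/2}$. When $u=0$ we look back only to time 0. If the lane is visited in $[u,u+T]$, stepping back to smaller values of $f$ shows that $\sigma\le u+T$.

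Condition on the past at $\sigma$. We may assume that the target is not visited then. The part $\Lambda$ of the lane at distance less than $f(\sigma)$ is calm, contains the target, and has a triple point $z$ next to one end.

Take nested cubes $K_j\subset\Lambda$ at $z$, as in Lemma 6.3, with sides $r_j=100^j\in[\sqrt W,W/10]$. Let $K_j^\circ$ be the part of $K_j$ at depth at least $r_j/8$. These boxes are well separated, and their number tends to infinity. By Lemma 6.2(i), normalized heights in and near the middle of any calm cube of side at least $\sqrt W/4$ are bounded by a constant $H$.

*A short train of waves.* Let $J_0=H+C'$, with $C'$ a large constant, and put $p_0=0.8\,p(J_0)$. With probability at least $p_0$, the conclusion of Lemma 6.3 holds for half of the cubes $K_j$. By (F3) and Lemma 6.2(ii), the corresponding boxes $K_j^\circ$ are visited by time $\sigma+CW$. This is the only step whose probability does not tend to 1, and it does not involve $n$.

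*A long train.* Let $J_1=H+C''n$, with $C''$ large. At the first visit to $K_j^\circ$, all its triple points are within distance 2 of each other. So it contains a calm cube of side $r_j/4$ to which Lemma 6.3 applies with $J_1$.

Each such attempt succeeds with probability at least $0.9\,p(J_1)$. By Lemma 3.1, the probability that half of the boxes are visited and all attempts fail tends to 0. A success gives a connected set of diameter at least $\sqrt W/40$ on which the locally defined time $t'_{J_1}$ is at most $\sigma+CW$, and on which the local initial heights are at most $H$.

*Arrival at the target.* Define $t_k$ on $\Lambda$ from time $\sigma$, with heights whose minimum is in $\{H,H+1,H+2\}$. By (F4), $t_{J_1}\le\sigma+CW$ on the set just found. Apply Lemma 3.3, with a union bound over the location of this set. With probability $1-o(1)$ we get $t_{J_1}\le\sigma+C\ell$ on a connected set of diameter $W/10$ in the middle of the target.

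By Lemma 6.2(i), the initial heights there are at most $H+Cn$. By (F3), Lemma 6.2(ii) and the choice of $J_1$, the target is visited by time $\sigma+C\ell+1$. ∎

## 7. On the whole lattice

Proposition 6.1 produces a visit that may be earlier than the one we started from. We first use it to spread triple points in space, and then arrange for progress in time.

**Bands.** Tile $\mathbb Z^2\times[0,W)^{d-2}$ by *squares* of width $2nW$, indexed by $\mathbb Z^2$. For each edge of $\mathbb Z^2$, its *band* consists of $n$ parallel lanes through the two squares, with gaps $W$ between them and $W/2$ at the sides. If two perpendicular edges share a vertex, each lane of one band crosses each lane of the other in a target.

A band is *full* in the window $[mT,(m+1)T]$ if a third of its lanes are visited in that window. Fix a crossing lane, and apply Lemma 3.1 to the variables
$$\mathbf 1(\text{target not visited})\,\big(1+p_0\mathbf 1(\text{lane visited})\big),$$
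one for each lane of the band. By Proposition 6.1 their means are at most $1+o(1)$.

So, except with probability $8n(1+p_0)^{-n/3}$, if the band is full then every crossing lane is visited within one window of it. Each crossing band is then full in one of three windows. For $m=0$ this requires the lanes to start with at most two colors. Since $p_0$ does not depend on $n$, we can fix $n$ and then $W$ to make the error as small as we wish.

**Tiles.** We amplify this estimate by a hierarchical argument of the kind used in [12].

A *0-tile* is a square together with a window of length $2T$. It is *full* if a band through the square is full in one half of that window. It is *bad* if the implication above fails for a band through the square, in one of the two halves or an adjoining window of length $T$. Then
$$\text{a full tile that is not bad makes the four neighboring squares full within one window.}\tag{$*$}$$

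Put $b=10^5$. A *$j$-square* consists of $b\times b$ $(j-1)$-squares, and a *$j$-window* of $10b$ $(j-1)$-windows. A $j$-tile is full if $b/4$ of its rows, or $b/4$ of its columns, contain a full $(j-1)$-tile. It is bad if the surrounding $3\times3\times3$ array of $j$-tiles contains at least $b/10$ bad $(j-1)$-tiles.

Property $(*)$ passes from $j-1$ to $j$. Indeed, say that many rows contain a full tile. One of them has no bad tile, and fullness spreads along it across the array. It then spreads along a column with no bad tile in each third of the array. After at most $5b$ steps, every row of all nine $j$-squares has been reached, and in each square a third of the rows are reached in the same $j$-window. If the array has no bad $(j-1)$-tile at all, a single full $(j-1)$-tile is enough.

Let $\epsilon_j$ bound the probability that a $j$-tile is bad, for driven processes whose relevant lanes start with at most two colors. A bad $j$-tile requires four bad $(j-1)$-tiles whose indices are congruent modulo 10. By Lemma 3.1 and the Markov property,
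$$\epsilon_j\le(270\,b^3\epsilon_{j-1})^4\le\epsilon_{j-1}^2,$$
provided that $\epsilon_0$ is small. Thus $\epsilon_j\le\epsilon_0^{2^j}$.

**Corridors.** Let $N=2^I$. A *corridor* is a rectangle of $I$-squares of width 100 and length $400N$. A *section* is a $100\times100$ part of it.

**Lemma 7.1.** *There are $p_1>0$ and $a$, independent of $I$, such that the following holds for large $I$ and $U=N^a$. Consider a driven process in the neighborhood of a corridor whose radius is half the corridor's width. If the corridor is visited at time 0, then any given section is visited during $[1,U]$ with probability at least $p_1$.*

*Proof.* Freeze three sites of different colors until time 1. Call a square *hot* if, at time 1, all three colors occur within distance 1 of the $3\times3$ squares around it. Let $x$ be a hot square of the corridor nearest to the section in the long direction. If $x$ lies in the section, paint a triple point there.

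Otherwise the squares strictly nearer than $x$ form a rectangle $R$ that contains the section, and each lane in $R$ has at most two colors. Choose a band in $R$ at depth 20 squares, within a bounded distance of $x$. By Lemma 3.2, paint a triple point at a corner of each of its lanes, changing no color in any lane of $R$. This is possible because a corner has two neighbors outside all lanes. The cost does not depend on $I$.

Restart the clock with the painted process. We have a full 0-tile. From a full $j$-tile, use $(*)$ to walk at most $100b$ steps into $R$, to a depth of twenty $(j+1)$-squares. If there is no bad $j$-tile nearby, we obtain a full $(j+1)$-tile within a bounded number of windows. At level $I$, walk at most $500N$ steps to the middle of the section.

The probability of failure is at most an absolute constant times $\sum_j b^3\epsilon_j+N^2\epsilon_I$, which is less than $0.1$. A full tile implies a triple point in it or in a square next to it. The total time is polynomial in $N$. ∎

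**Proof of Theorem 4.** Form bands of $N$ corridors, exactly as we formed bands of $n$ lanes. Say that such a band is *active at $t$* if half of its corridors are visited during $[t,t+U]$.

Apply Lemma 7.1 at the first visit after $t$ to each corridor, and use Lemma 3.1. Except with probability $4N(1-p_1)^{N/2}$, if a band is active at $t$ then every crossing corridor is visited during $[t+1,t+2U]$. Each crossing band is then active at $t+1$ or at $t+1+U$.

Number the bands along the first axis by $i\in\mathbb Z$. Call $(i,m)$ *occupied* if band $i$ is active at an integer time in $[100Um,\ 100Um+10U]$. Passing to a crossing band and back advances time by at least 2 and at most $2U+2$. Repeat this until time $100U(m+1)$ is first reached, and then pass to bands $i\pm1$.

Thus, if $(i,m)$ is occupied, so are $(i\pm1,m+1)$, except on an event of probability at most $CUN(1-p_1)^{N/2}$. This tends to 0 as $I\to\infty$. By Lemma 3.1 and the Markov property, these exceptional events obey a product bound once their indices are separated by an absolute constant.

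Fix $I$ large. The usual contour argument for oriented percolation [1, 5] shows that if band 0 starts with a triple point in every corridor, then $(0,m)$ is occupied with probability at least $1/2$ for every even $m$.

From any coloring with all three colors, Lemma 3.2 produces such a start with positive probability. So for every $t\ge1$, with probability bounded below, a fixed box contains three colors at some time in a bounded interval ending at $t-1$. Paint a triple point at the origin and freeze it until time $t$. This proves (i).

For (ii), start from the uniform product measure and take a subsequential limit of the time averages of the law of $X_t$. The limit is stationary and translation invariant. By (i), it gives positive probability to the event that all three colors occur. A missing color stays missing, so conditioning on this event preserves stationarity. By translation invariance, each color then occupies infinitely many sites. ∎

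## 8. Concluding remarks and open problems

### 8.1. Equal rates

We used the inequality of the rates only in Lemma 6.2, where it forces every third gap between waves in a clean region of size $r$ to be of order $r$. With equal rates, we expect such a region to hold a number of waves that grows with $r$. Lemma 5.1 controls only a fixed number. So our method does not cover the original model of [2].

**Conjecture 8.1.** The conclusions of Theorem 1 hold for equal rates in every dimension $d\ge2$.

### 8.2. Low dimensions

High dimension was used only to verify (I), and we made no attempt to optimize $d_0$. The assumption $d\ge3$ has a separate role. It makes failures at scale $w$ much less likely than the survival of a single site for time $w$. In the plane these two probabilities should both be exponential in $w$, so Section 5 would need a new idea there.

**Question 8.2.** Does (I) hold in every dimension $d\ge3$ when the rates are sufficiently close to each other?

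By Theorem 4, a positive answer would give coexistence in $\mathbb Z^3$ for an open set of rates.
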